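\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bx}{\mathbin{\square}}
\newcommand{\fb}{\varphi_{\mathrm{bot}}}
\newcommand{\ft}{\varphi_{\mathrm{top}}}
\setlist{itemsep=1pt}

\title{A proof of Ruskey's Gray code conjecture\\
for all sufficiently large posets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1988, F.~Ruskey conjectured that the linear extensions of a finite
poset can be listed, each exactly once, so that consecutive ones differ
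by a transposition, whenever the even and the odd extensions are equally
numerous. Permutations of a multiset, the subject of Lehmer's conjecture,
are the case of disjoint chains. There all the parity defects have one
sign. In a general poset they have both signs, and a listing must cancel
them against each other across the whole graph. We prove Ruskey's
conjecture for every poset with sufficiently many linear extensions, with
no restriction on its shape. Up to elements that are comparable to all
others, at most finitely many counterexamples can therefore exist. The
proof covers the linear extensions by \emph{bundles} of long parallel
paths, in which parity can be transported like a flow. An isoperimetric
inequality for the order polytope shows that the required flow exists.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Ruskey's conjecture}

A \emph{word} of a finite poset $P$ is a linear extension, written as a
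sequence of the elements of $P$. For example, a chain $a<b<c$ together
with an unrelated element $x$ has the words
\[
  xabc,\qquad axbc,\qquad abxc,\qquad abcx .
\]
The \emph{transposition graph} $G(P)$ joins two words when they differ by
exchanging two letters. It is bipartite, since a transposition changes
the sign of a permutation. The poset is \emph{sign-balanced} if the two
classes have equal size.

\begin{conjecture}[Ruskey {\cite{ruskey88}, \cite[\S5]{ruskey92}}]
\label{conj}
If $P$ is sign-balanced, then $G(P)$ has a Hamiltonian path.
\end{conjecture}

The conjecture is recorded as open in the surveys of M\"utze
\cite[\S5.5]{mutze} and of Chan and Pak \cite[Conjecture~12.3]{chanpak},
and by Soukup \cite{soukup}. Ruskey \cite{ruskey92} settled it for
disjoint unions of chains, whose words are the permutations of a
multiset, and Stachowiak \cite{stach92} showed that adjacent swaps
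suffice there. For the multisets that are not sign-balanced, Lehmer
\cite{lehmer} conjectured that a listing by adjacent swaps exists once
some out-and-back steps are allowed. Verhoeff \cite{verhoeff} has recently
proved this.

These results rest on a special feature of multisets. Group the positions
in consecutive pairs, and flip the first pair that holds two incomparable
letters. This involution reverses signs. Its fixed points are called
stutters for multisets and \emph{domino tableaux} in general
\cite{ruskey92,stanley}. All stutters have the same sign, so a multiset is
sign-balanced only if it has none. A general poset can have many domino
tableaux of each sign, and can be balanced merely because two unrelated
counts agree. Computing the imbalance is in fact \#P-hard \cite{stach97}.
A proof of Conjecture~\ref{conj} has to turn such an equality of numbers
into a path.

\subsection{The result}

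Write $K(P)$ for the least number of elements whose removal leaves a chain.

\medskip\noindent\textbf{Main theorem} (Theorem~\ref{main}).
\emph{There is a constant $N_0$ such that $G(P)$ has a Hamiltonian path
for every sign-balanced poset $P$ with at least $N_0$ linear extensions.
If moreover $K(P)\ge3$ and $G(P)$ has no vertex of degree one, then
$G(P)$ has a Hamiltonian cycle.}
\medskip

An element comparable to all others can be deleted without changing
$G(P)$. Only finitely many posets without such elements have fewer than
$N_0$ words, so the theorem leaves finitely many cases of the conjecture.
We do not settle these, and we do not compute $N_0$. The theorem covers,
for instance, the standard tableaux of all large sign-balanced skew
shapes. Through posets of width two, it also covers all large intervals of
Young's lattice with equally many partitions of even and odd size.

\subsection{The proof in outline}

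Sliding one letter through a word traces a path, which we call a
\emph{column}. A \emph{bundle} is a connected family of parallel columns.
Two neighboring columns can be traversed separately, or together by one
snake that zigzags between them. A snake carries one unit of parity along
the bundle. It can be started at any vertex, moved sideways, and cancelled
against a snake of the opposite sign (Figure~\ref{fig}). A bundle thus
behaves like a pipe, and the $4$-cycles between its columns allow all its
paths to be glued together.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.55]
\draw[gray!40] (0,0) grid (5,5);
\draw[very thick] (0,-0.5)--(0,0)--(1,0)--(1,1)--(0,1)--(0,5.5);
\draw[very thick] (1,5.5)--(1,2)--(2,2)--(2,-0.5);
\draw[very thick] (2,5.5)--(2,3)--(3,3)--(3,5.5);
\draw[very thick] (3,-0.5)--(3,2)--(4,2)--(4,-0.5);
\draw[very thick] (5,-0.5)--(5,3)--(4,3)--(4,4)--(5,4)--(5,5)--(4,5)--(4,5.5);
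\foreach \x in {0,...,5}{\foreach \y in {0,...,5}{\fill (\x,\y) circle (2.5pt);}}
\end{tikzpicture}
\caption{Six columns of a bundle. The snake at the lower left is
transferred to the upper right, across two straight columns.}
\label{fig}
\end{figure}

We partition the words into bundles and regard the imbalance of each
bundle as a supply or a demand. By the max-flow min-cut theorem, these can
be matched unless a small set of words separates many supplies from many
demands. We rule this out with an isoperimetric inequality, after showing
that the supplies are thinly spread.

The partition is built in one way when $K(P)$ is large and in another when
it is bounded. There remain the graphs that are essentially one- or
two-dimensional, where the isoperimetric inequality leaves no room. These
are covered directly by a few explicit families of bundles.

\subsection{Relation to prior work}

Earlier cases of the conjecture include ranked posets in which every
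non-maximal element has at least two upper covers \cite{pr91}, and certain
disjoint unions \cite{stach92}; see \cite{mutze} for more. For arbitrary
posets, Pruesse and Ruskey \cite{pr94} gave a listing with one or two
adjacent swaps per step.

Several of our devices are borrowed. Sliding two minimal elements is the
recursion of \cite{pr94}, and the boxes of Section~\ref{sec:boxes} are a
variant of it. Gluing cycles across $4$-cycles is used in
\cite{csw,stach92,verhoeff}. The plan of splitting the words into
products and gluing these follows Verhoeff's partition into hypercubes
\cite{verhoeff}. Lemma~\ref{states}(b) uses a simple case of the
reconfiguration of matchings \cite{ito}. Isoperimetry for linear
extensions was developed for random sampling by Karzanov and Khachiyan
\cite{kk} and by Dyer and Frieze \cite{df}. To our knowledge, the
reduction of the conjecture to a flow problem (Section~\ref{sec:routing})
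and the estimates that solve it (Section~\ref{sec:thick}) are new.

Our paths use non-adjacent transpositions, as the conjecture permits. The
main theorem therefore does not imply the adjacent-swap theorems of
\cite{stach92,verhoeff}, and it does not rely on them.

\subsection{Organization}

Section~\ref{sec:prelim} sets up notation, and Section~\ref{sec:inherited}
lists the results we quote. Sections~\ref{sec:boxes} and~\ref{sec:bundles}
develop the tools, and Section~\ref{sec:routing} proves a general routing
theorem. Sections~\ref{sec:thick}--\ref{sec:low} treat the three kinds of
posets, and Section~\ref{sec:main} puts them together.

\section{Preliminaries}\label{sec:prelim}

\subsection{Words, columns, and floaters}

Let $V(P)$ be the set of words and $e(P)=|V(P)|$. We write $a\parallel b$
for incomparable elements. A \emph{jump} of a word $w$ is a pair of
consecutive incomparable letters, and $j(w)$ is the number of jumps.
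Swapping the letters of a jump gives the edges of the connected spanning
subgraph $A(P)$ of $G(P)$. The sign of $w$ relative to a fixed word is
$\sigma(w)$, and $\sigma(U)=\sum_{w\in U}\sigma(w)$. We omit $P$ when it is
clear. When we say that a set of words \emph{is} a path or a Cartesian
product, we mean that $G$ contains that graph on this set.

The \emph{$x$-column} over a word $b$ of $P-x$ consists of the words that
become $b$ when $x$ is deleted. It is a path in $A$, and the position of
$x$ is the \emph{height} of a word on it. If $b$ and $b'$ are adjacent in
$G(P-x)$, then words of equal height over $b$ and $b'$ are adjacent in
$G(P)$.

An element is \emph{idle} if it is comparable to all others. Deleting it
changes none of $G$, $A$ and $K$. Let $n(P)$ be the number of non-idle
elements.

Fix a longest chain, the \emph{spine}. The other $K$ elements are the
\emph{floaters}. Every jump involves a floater, so $A$ has maximum degree
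at most $2K$. The \emph{range} of a floater is the non-empty interval of
spine elements incomparable to it. A \emph{stretch} is an interval of the
spine that lies in at least one range, and that every range contains or
misses. For a given stretch, $X$ denotes the set of floaters whose ranges
contain it. Every other floater is below or above the whole stretch. If
$K\ge1$, some stretch has at least $(n-K)/(2K)$ elements.

\begin{lemma}\label{pendant}
If $P$ has no idle element and $G(P)$ has two vertices of degree one, then
$P$ is a disjoint union of two chains.
\end{lemma}

\begin{proof}
A word of degree one has one jump, so it is a concatenation of two chains.
Let $a$ and $b$ be their first letters. As $a$ is not idle, $a\not<b$.
Hence $a,b$ are the minimal elements of $P$, and the second chain is
$\{z:z\ge b\}$. So the word is determined by its first letter. If there
are two such words, then $\{z:z\ge a\}$ and $\{z:z\ge b\}$ are both chains.
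They cover $P$, and a common element would be idle.
\end{proof}

\subsection{Sequences of posets}

The main theorem is proved by contradiction, using a sequence of posets
without idle elements in which $n\to\infty$. We suppress the index. A
quantity is $O(1)$ if it is bounded along the sequence and \emph{large} if
it tends to infinity. Assertions are meant for all late enough members.

After passing to a subsequence, either $K$ is large or $K$ is constant. We
call the sequence \emph{thick} or \emph{thin} accordingly. In a thin
sequence we may also assume that each range has size $O(1)$ or large. A
floater with a large range is \emph{long}. There is at least one.

\subsection{Gluing}

A \emph{switch} of a subgraph $F$ is a $4$-cycle that has two opposite
edges in $F$ and its other two edges outside $F$.

\begin{lemma}[Gluing]\label{glue}
Let $F$ be a spanning subgraph of $G$ whose components are cycles and at
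most one path. Suppose that the union of $F$ with some vertex-disjoint
switches is connected. Then $G$ has a Hamiltonian path. It has a
Hamiltonian cycle if $F$ has no path component.
\end{lemma}

\begin{proof}
If a switch meets two components, exchange its two edges in $F$ for the
other two. This merges the components, keeps all degrees, and leaves the
other switches intact. Repeat until one component remains.
\end{proof}

\section{Inherited base results}\label{sec:inherited}

Besides the max-flow min-cut theorem, we use four published results.

\begin{theorem}[Pruesse and Ruskey \cite{pr94}]\label{prism}
If $P$ is not a chain, then $A(P)\bx K_2$ has a Hamiltonian cycle.
\end{theorem}

Projecting the cycle shows that $A(P)$ has a spanning tree of maximum
degree at most $4$. The same holds for a product of such graphs and of
paths, since it is the graph $A$ of an ordinal sum.

Call $a\parallel b$ \emph{twins} if they have the same relations to all
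other elements. Exchanging twins is always a valid transposition. So
$G(P)$ is then spanned by $A(P')\bx K_2$, where $P'$ has the extra relation
$a<b$. Hence the main theorem holds for posets with twins.

\begin{theorem}[Eades, Hickey and Read \cite{ehr}; Buck and Wiedemann
\cite{bw}]\label{twochains}
A disjoint union of two chains is sign-balanced exactly when both have an
odd number of elements, and then $A(P)$ has a Hamiltonian path.
\end{theorem}

\begin{theorem}[Haxell \cite{haxell}]\label{haxell}
If the vertices of a graph of maximum degree $D\ge1$ are partitioned into
sets of size at least $2D$, then some independent set meets all of them.
\end{theorem}

\begin{theorem}[Dyer and Frieze \cite{df}]\label{iso}
If $U\subseteq V(P)$ and $|U|\le e(P)/2$, then $|U|$ is at most $n(P)$
times the number of edges of $A(P)$ that leave $U$.
\end{theorem}

This is the form that their isoperimetric inequality takes for the order
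polytope. The inequality concerns a convex body of diameter $1$ in any
norm, and two subsets at distance at least $t$. It says that the smaller
subset has at most $1/(2t)$ times the volume of the rest of the body. Use
the maximum norm and the triangulation into one simplex of volume $1/n!$
per word. Making the simplices of $U$ lie at distance $t$ from the others
costs volume $2tn/n!$ per edge leaving $U$, up to $O(t^2)$. Now let
$t\to0$.

\section{Two tools: boxes and long paths}\label{sec:boxes}

\subsection{Boxes}

Fix an arbitrary priority order on the elements of $P$. Let $S$ be a
subposet that is not a chain. First \emph{strip} $S$: as long as it has a
least element, set that element aside. Then let $a,b$ be the two minimal
elements of highest priority in what remains. We call them the \emph{pair}.

In a word of the stripped poset, the \emph{stop} of $a$ is the first letter
above $a$, and likewise for $b$. A missing stop counts as coming after all
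letters. The \emph{slider} $x$ is the member of the pair whose stop comes
later, with $x=b$ in a tie. Let $y$ be its stop. Let $I$ be the set of
letters before $y$ other than $x$, and let $J$ be the set of letters after
$y$. Then $x$ is incomparable to all of $I$, and $I$ contains the other
member of the pair.

The choice of slider does not depend on the order within $I\cup\{x\}$. So
the words with given $(x,I,y)$ form the product
\[
  (\text{path on } h \text{ vertices})\bx G(I)\bx G(J),
  \qquad h=|I|+1\ge2 ,
\]
where the path records the position of $x$. We call this a \emph{step} with
\emph{side} $h$. From now on, a \emph{stop} means the stop of a slider. An
adjacent swap can change $(x,I,y)$ only if it moves $y$.

Start with the single \emph{part} $P$. Repeatedly apply a step to the
leftmost part that is not a chain, and replace that part by $I$ and $J$.
When all parts are chains, the words that have gone through the same steps
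form a \emph{box}. The boxes partition $V(P)$. Each is a product of $d$
paths, one for each step, and only the sliders move within it.

\begin{lemma}[Boxes]\label{boxes}
Let $w$ lie in a box with $d$ steps.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $z,z'$ are consecutive among the non-sliders of $w$ and neither is
a stop, then $z<z'$.
\item $d/2\le j(w)\le4d$.
\item A step with side $h$ lowers the sum of $K$ over the parts by at most
$h+1$.
\item If $P$ is not a chain, $G(P)$ splits into paths with two or three
vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Different parts are separated by stops. So $z$ and $z'$ lie in one part
until $z$ is stripped or that part is a chain.
(b) Every slider has an incomparable neighbor, and by (a) every jump
involves a slider or a stop.
(c) The stripped elements extend any chain of $J$.
(d) Every box has a Hamiltonian path with at least two vertices.
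\end{proof}

\subsection{Long paths}

Let $\Delta_k(L)$ be the grid graph on the integer points
$0\le x_1\le\dots\le x_k\le L$. Put $N=\lfloor L/10\rfloor$. The triangle
$\Delta_2(L)$, with coordinates $(u,v)$, is the disjoint union of the
following paths, each with at least $2N$ vertices.
\begin{enumerate}[label=(T\arabic*)]
\item For each $u\le4N$, a line on which $v$ runs up to $L$. It starts at
$v=u$ if $u\le N$, and at $v=u+2N$ otherwise.
\item For each $v>6N$, the line on which $u$ runs from $4N+1$ to $v$.
\item For $0\le i<N$, the zigzag given by $u>N$, $v\le6N$ and
$v-u\in\{2i,2i+1\}$.
\end{enumerate}

\begin{lemma}[Long paths]\label{long}
For every $K$ there is $c>0$ such that, if $1\le K(P)\le K$, then $G(P)$
splits into paths with at least $\max(2,c\,n(P))$ vertices.
\end{lemma}

\begin{proof}
By Lemma~\ref{boxes}(d) we may assume that $n(P)$ exceeds any given
constant. For fixed $k\ge1$, the graph $\Delta_k(L)$ splits into paths of
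length $\Omega(L)$. This is clear for $k=1$ and was just shown for $k=2$.
For $k\ge3$, vary $x_1$ where $x_2\ge L/2$. Elsewhere fix $x_1,x_2$ and
apply induction to the other coordinates.

Take a longest stretch, and number its inner gaps $0,\dots,L$. Consider the
words with $k\ge1$ floaters in these gaps. Fixing the order of these
floaters and everything outside the stretch leaves a copy of $\Delta_k(L)$.
Split each copy as above.

The words with $k=0$ are appended to the paths with $k=1$. If some element
of $X$ precedes the stretch, slide the last such element to the right into
gap $0$. Otherwise slide the first element of $X$ to the left into gap $L$.
The words sent to a given end of a path form a continuation of that path.
\end{proof}

\section{Bundles}\label{sec:bundles}

\subsection{Snakes and moves}

\begin{definition}
A \emph{bundle} in $G$ has a connected graph $B$ as its \emph{base}. For
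each $b\in B$ it has a \emph{column} of vertices $(b,k)$, where the height
$k$ runs through an interval. It has the \emph{vertical} edges
$(b,k)(b,k+1)$, and the \emph{horizontal} edges $(b,k)(b',k)$ for all base
edges $bb'$ and all common heights. Its \emph{core} is the set of heights
common to all columns. We write $\nu$ for the size of a maximum matching
of $B$.
\end{definition}

A \emph{factor} of a bundle is a spanning subgraph with degrees $1$ and
$2$. Its vertices of degree $1$ are its \emph{terminals}. It is
\emph{coherent} if its union with some vertex-disjoint switches is
connected.

We build factors from the bottom up. In a range of heights, a column is
\emph{straight} if all its vertical edges are used. A base edge carries a
\emph{snake} of sign $s$ if we use all horizontal edges between its two
columns, and those of their vertical edges whose lower end has sign $s$. A
\emph{state} is a set of disjoint snakes, all other columns being straight.
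Its \emph{flux} is the sum of their signs.

A state can be changed, within two consecutive heights, by these
\emph{moves}.
\begin{description}
\item[Start.] Let $b,b'$ be adjacent straight columns and $t=(b,k)$. Keep
only the downward edge at $t$, and both vertical edges at $(b',k)$. Above
them continue with a snake of sign $-\sigma(t)$. Then $t$ is a terminal.
\item[End.] This is the mirror image. A snake ends at a terminal $t$, which
may be any of its vertices that has the sign of the snake.
\item[Pivot.] Let $ab$ be a snake and $c$ a straight neighbor of $b$. Choose
$k$ so that $(b,k)$ has the sign of the snake. Make $a$ straight from
height $k$ on, and join $(b,k)$ to $(c,k)$. The snake continues on $bc$.
\item[Transfer.] Let a base path with straight interior lead from a snake
to a disjoint edge $f$ with straight ends. End the snake at a terminal in
the first column of the path. Join this terminal horizontally to the next
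column, and delete a vertical edge at the vertex reached. This creates a
new terminal of the same sign. Continue along the path, deleting upward and
downward edges alternately. At the vertex reached in $f$, start a snake.
It has the sign of the old one (Figure~\ref{fig}).
\item[Cancel.] If $f$ instead carries a snake of the opposite sign, proceed
in the same way and end that snake at the vertex reached.
\end{description}
Only a start or an end leaves a terminal $t$, and it changes the flux by
$-\sigma(t)$. Before and after every move we insert a \emph{rest}: a range
of heights in which the state is constant. The rest is taken long enough to
hold vertex-disjoint switches, made of vertical edges, for all base edges
with a straight end. Its length depends only on the maximum degree of $B$.

\begin{lemma}[Changing the state]\label{states}
\mbox{}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Any state can be reduced by cancelling to one whose snakes all have
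the same sign.
\item Let $k<\nu$. Any two states with $k$ snakes, all of one given sign,
are linked by pivots and transfers. We can arrange that every column is
straight during some rest. The number of moves is bounded in terms of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A shortest path between snakes of opposite signs has straight interior.

(b) A snake on $e$ can be moved to any edge $f$ that avoids the other
snakes. If $f$ meets $e$, pivot. Otherwise take a shortest path from $e$ to
$f$, and transfer the last snake met by it to $f$. If this was not $e$,
repeat with the vacated edge in place of $f$.

Fix a matching $N$ with $k+1$ edges. Suppose that $i\ge1$ snakes lie
outside $N$. They have $2i$ ends, so one of the $i+1$ unused edges of $N$
meets at most one snake. Hence one more snake can be moved into $N$. Thus
every state can be moved into $N$, and the $k$-subsets of $N$ are linked to
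each other. Finally, every column is avoided by some $k$-subset of $N$.
\end{proof}

\subsection{Caps}

A \emph{cap} closes the columns at their upper ends, and produces a state
that runs down to the core. Caps at the lower ends are symmetric.

Two adjacent columns with the same top height can be closed as a
\emph{couple}, by the horizontal edge between their tops. Any one vertex of
a couple can be made a terminal by an end move. The couple then carries a
snake below that vertex; otherwise we call it \emph{unused}. A third,
straight column whose top is adjacent to the terminal is closed by joining
the two. In particular three consecutive columns with the same top can be
closed as a \emph{triple}. Its snake has the sign of the middle top vertex.

So any base path with at least two vertices and constant top height can be
capped by couples and at most one triple. The resulting flux is minus the
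sum of the signs of the tops. At the lower end it is plus the sum of the
signs of the bottoms. A cap may also leave a straight column with a
\emph{free end}.

Let $\fb$ and $\ft$ be the fluxes of the two caps of a bundle
$\mathcal B$. Cut the core between two heights, and sum
$\sigma(w)\deg(w)$ over each side, using its own cap. Only the cut edges
contribute, and we obtain
\begin{equation}\label{flux}
  \fb-\ft=2\sigma(\mathcal B)-\sigma(\{\text{free ends}\}).
\end{equation}

\begin{lemma}[Coherence]\label{coherent}
A factor made of two caps and a sequence of moves is coherent if every base
edge has a straight end during some rest.
\end{lemma}

\begin{proof}
Add the switches of all rests. It suffices to show that no move disconnects
a column. In a start or an end, one of the two straight columns runs into
the snake, and a switch joins it to the other. In a pivot, the old snake
runs into $a$, and $c$ runs into the new snake. A switch joins the old snake
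to $c$. In a transfer or a cancellation, the lower halves of the crossed
columns are joined by switches to the first column of the path, and so are
their upper halves.
\end{proof}

Now consider the $x$-columns of a poset $Q$. In a word of $Q-x$, let $y$ be
the first letter above $x$, and let $I$ and $J$ be the sets of letters
before and after $y$. The words with the same $(I,y,J)$ form a \emph{top
class}. It is a copy of $G(I)\bx G(J)$, and its columns have the same top
height. If $x$ is maximal, there is a single class. \emph{Bottom classes}
are defined dually. A word is \emph{singular} if it is alone in its class.
Only these words need special care.

\begin{lemma}[Partners]\label{partner}
Let $K(Q)\ge3$, and suppose that $Q$ has no twins or has three long
floaters. Every singular word whose column has at least three vertices has
a \emph{partner}: a class that is a path $w_1\dots w_m$, with $w_1$
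adjacent to the word. Distinct singular words have distinct partners, and
one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The partner's columns end one step higher, and $m\ge2$.
\item They end at the same height. If $m=1$, the two words are each other's
partners.
\item They end one step lower, $m\ge2$, and the top of the singular column
has degree one in $G(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $I$ and $J$ are chains. As $K(Q)\ge3$, the letter $y$ exists and
$I\cup J$ is not a chain. So the last letter $c$ of $I$ and the first letter
$z$ of $J$ exist, and $c\parallel z$.

If $y\parallel z$, swap them. When $x\parallel z$ we reach the class
$(I+z,y,J-z)$, which gives (A). When $x<z$ we reach $(I,z,J-z+y)$, which
gives (B). If $y<z$, then $c\parallel y$. Swapping these leads to
$(I-c,y,J+c)$. The word $IxyJ$ has a single jump, so (C) holds.

In (B) and (C) the partner $(I',y',J')$ has $I'$ a chain, and exactly one
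letter of $J'$ is incomparable to $y'$. This determines the singular word.
In (A), $I'$ is not a chain. If two singular words led to it, by moving $z$
and $z'$, then $z,z'$ would be twins. They would also be the only
incomparable pair of $Q-x-y$, which is impossible with three long floaters.
\end{proof}

A singular column is now capped with its partner. In case (B), concatenate
it with the path $w_1\dots w_m$. In case (C), leave a free end. In case (A)
with $m\ne3$, make $w_1w_2$ a couple and attach the singular column to it.
In case (A) with $m=3$, make $w_2w_3$ a couple, and couple the singular
column with the column of $w_1$ minus its top. Join that top vertex to the
vertex below it and to the top of $w_2$, making both of these terminals of
their couples.

At an end where all columns stop at the same height, simply concatenate
each singular word with its partner.

\section{Routing parity through a scaffold}\label{sec:routing}

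\subsection{Scaffolds}

Fix an integer $M\ge30$ and a sequence of posets. Suppose that $V$ is
partitioned into \emph{cells}. Each cell is the product of a path with at
least $M$ vertices, its \emph{line}, and a \emph{base} that has a spanning
tree of maximum degree at most $4$. The edges of these products have
\emph{rank~$1$}. Let $G^*$ be their union with $A$. A \emph{separation} is a
pair $(U,Z)$ of vertex sets such that $|U|\le|V|/2$ and every edge of $G^*$
leaving $U$ has an end in $Z$.

Suppose also that each base is split into paths. The product of the line
with such a path is a \emph{sheet}. Its \emph{width} is its number of
columns. A sheet of width less than $30$ is \emph{narrow}. Every other sheet
is cut into \emph{regular bundles} of widths between $30$ and $90$, at most
one width being odd.

Two paths of large length in $G^*$ are \emph{parallel} if $G^*$ has a
matching between them that misses $O(1)$ of their vertices. A path in a
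sheet is a \emph{transversal} if the sheet splits into sets of equal size,
connected in $G^*$, each containing exactly one vertex of the path.

\begin{definition}
These data form an \emph{$(M,W,D)$-scaffold}, where $W\ge90$, if the
following hold.
\begin{enumerate}[label=(S\arabic*)]
\item The narrow sheets and some regular bundles are grouped into $O(1)$
\emph{merged bundles}, each with at most $W$ columns. The columns of a
merged bundle start at the same height and have large lengths that differ
by $O(1)$. Each of its ends has a cap with at least $10$ unused couples.
Any free end has degree one in $G$.
\item The remaining edges of $A$ have rank $2$ or $3$, and each vertex lies
on at most $D$ of them. They are partitioned into \emph{families} of equal
rank. A family is the set of \emph{rungs} $K_2\times\{t\}$ of a subgraph
$K_2\bx T$, where $T$ is a tree of maximum degree at most $4$ with at least
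$M/2$ vertices. The other edges of this subgraph, its \emph{rails}, have
smaller rank.
\item For each $\varepsilon>0$, all but $O(1)$ sheets can be declared
\emph{heavy} so that every separation satisfies
\[
  \sum_{H\text{ heavy}}\frac{|H\cap U|}{|H|}\le\varepsilon|Z| .
\]
Call a path of large length \emph{tethered} if a chain of $O(1)$ parallel
paths leads from it to a transversal of a heavy sheet. Then every other
sheet contains a tethered path, and every column of a sheet that meets a
merged bundle is tethered.
\end{enumerate}
\end{definition}

The merged bundles and the remaining regular bundles partition $V$. Call a
bundle \emph{special} if it is merged or lies in a sheet that meets a merged
bundle.

\begin{lemma}\label{smallsep}
If $(U,Z)$ is a separation with $|Z|=O(1)$, then $U$ contains no sheet. Nor
does it contain all but $O(1)$ vertices of a special bundle.
\end{lemma}

\begin{proof}
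Apply (S3) with $\varepsilon|Z|<1/2$. Then $U$ contains less than half of
every heavy sheet. So in either situation $U$ would contain all but $O(1)$
vertices of a tethered path. This property passes to parallel paths, and
hence to a transversal of a heavy sheet. All but $O(1)$ of the connected
sets of that sheet then meet $U$ and avoid $Z$. They lie in $U$, a
contradiction.
\end{proof}

\subsection{The routing theorem}

\begin{theorem}[Routing]\label{routing}
Take a sequence of sign-balanced posets in which $G$ has at most one vertex
of degree one. Suppose that it has an $(M,W,D)$-scaffold for every $M$, with
$W$ independent of $M$ and $D=O(\log M)$. Then $G$ has a Hamiltonian path,
and a Hamiltonian cycle if it has no vertex of degree one.
\end{theorem}

\begin{proof}
We choose constants $s$, $m$, $M$ in this order, each sufficiently large in
terms of $W$ and the earlier ones.

\medskip\noindent\emph{Step 1: prescribing terminals in one bundle.}
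If a cap has a free end, add a second free end of the opposite sign on one
of its unused couples. By \eqref{flux}, every bundle then satisfies
$\fb-\ft=2\sigma(\mathcal B)$. Put $\beta=\max(|\fb|,|\ft|)$. Regular
bundles have $\beta\le1$, and all bundles have $\nu\ge\beta+9$.

Prescribe terminals at heights pairwise at least $s$ apart. In a merged
bundle, let them lie in the core at distance at least $s$ from its ends.
The \emph{running flux} starts at $\fb$ and changes by $-\sigma(t)$ at each
terminal $t$. Suppose that it ends at $\ft$ and never exceeds $\beta+5$ in
absolute value. We claim that there is a coherent factor with these
terminals and the free ends.

Before each terminal, use Lemma~\ref{states} to clear a base edge at its
column. Start a snake there, and cancel if necessary. Lemma~\ref{states}
also connects to the two caps and provides the rests that
Lemma~\ref{coherent} requires. This takes boundedly many heights per
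terminal. In a regular bundle, one terminal may be too near an end for
this. In that case choose the cap so that the terminal lies on an otherwise
unused couple. This does not alter the flux of the cap.

\medskip\noindent\emph{Step 2: a digraph.}
Cut every bundle into \emph{segments} of $m$ consecutive heights, counted
from the start of its lines. The last segment takes the remainder as well,
including the cap. The first and last segments of merged bundles are
\emph{closed}. They contain $O(1)$ vertices in all. The other segments are
\emph{open}. Two vertices are \emph{close} if they lie in equal or
consecutive segments of one bundle.

The segments are the nodes of a digraph with three kinds of arcs.
\begin{itemize}
\item \emph{Lengthwise} arcs join consecutive segments, in both directions.
\item \emph{Broad} arcs join, in both directions, two open segments of
different bundles that are linked by an edge of rank $1$. Such segments are
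linked by edges at $m$ consecutive heights of the same two columns.
\item An edge of rank $2$ or $3$ whose ends lie in open segments and are not
close gives a \emph{rigid} arc, from its positive to its negative end.
\end{itemize}

\medskip\noindent\emph{Step 3: a sparse set of short cycles.}
Cut the trees of (S2) into subtrees, so that each family splits into
\emph{prisms} with between $M/2$ and $2M$ rungs. Add prisms of rank $1$ as
follows. For each edge of the spanning tree of a cell's base that joins
different bundles, take its copies at $M$ consecutive heights in open
segments.

Let $\Gamma$ consist of all rungs, rails and bundle edges. Its maximum
degree is $O(D+W)$. We \emph{discard} the $O(1)$ prisms of rank $2$ or $3$
that are so near a closed segment in $\Gamma$ that the bounded construction
below could reach it.

Let $ww'$ be a rung or a rail, and let $q$ vertices be forbidden. We claim
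that there is a directed walk from the segment of $w$ to that of $w'$, in
which the ends of the rigid arcs are close neither to each other nor to a
forbidden vertex. Its length and its $\Gamma$-distance from $w$ are bounded
in terms of $q,m,W$, provided $M$ is large in terms of these.

For rank $1$, at most one lengthwise or broad arc is needed. For higher
rank, note that only boundedly many rungs of the prism have an end close to
a forbidden vertex. Also, a subtree with $t$ vertices has at least
$(t-1)/4$ vertices of each sign. So within bounded distance there is a rung
$zz'$ with neither end close to a forbidden vertex, where $z$ is positive
and on the side of $w$. Follow rails from $w$ to $z$, cross to $z'$, and
follow rails to $w'$. Replace these rails one at a time by induction on the
rank, forbidding the ends of the rigid arcs used so far. This proves the
claim.

Consequently every rung of a remaining prism has an \emph{option}: a short
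simple directed cycle through the segments of its two ends, whose rigid
arcs have ends that are pairwise not close. Indeed, take the arc of the rung
and return by the claim. If the ends of the rung are close, take just the
one or two segments that contain them.

Two options \emph{conflict} if they contain equal or consecutive segments.
Give each prism two copies of its set of options. An option conflicts with
at most $(D+2)^{C}$ others, where $C$ depends only on $m$ and $W$. This is
less than $M/4$ when $M$ is large. Theorem~\ref{haxell} therefore selects
two options for each remaining prism, with no conflicts at all. Call them
its \emph{transit cycle} and its \emph{gluing cycle}.

\medskip\noindent\emph{Step 4: from cuts to separations.}
Color the segments red, blue and grey, so that no lengthwise or broad arc
joins red to blue. Let $k$ be the number of grey segments plus the number of
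rigid arcs of transit cycles that lead from red to blue. We claim that some
set $Z$ with
\begin{equation}\label{Zbound}
  |Z|\le C'(k+1)
\end{equation}
meets every edge of $G^*$ whose ends have different colors. Here $C'$ does
not depend on the coloring.

Start with the vertices of the grey and the closed segments. This handles
rank $1$. If a prism of rank $2$ avoids this set, then each of its two sides
has a single color. If these colors differ, the prism was discarded, or its
transit cycle contributes to $k$. The transit cycles are disjoint, so this
happens $k+O(1)$ times. Add the vertices of these prisms, and of all prisms
of rank $2$ that met the set. This handles rank $2$. Repeat for rank $3$.

\medskip\noindent\emph{Step 5: the flow.}
Give the first segment of each bundle the supply $\fb$, and the last the
supply $-\ft$. A negative supply is a demand. The supplies sum to
$2\sigma(V)=0$. Allow the lengthwise and broad arcs without bound, and the
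rigid arcs of transit cycles with capacity $1$. Let at most $\beta+4$ units
pass through each segment, its own supply or demand included. We show that
an integral flow exists.

Otherwise the max-flow min-cut theorem gives a coloring as in Step~4 with
\begin{equation}\label{cut}
  (\text{positive supply on red and grey})-(\text{demand on red})
  >\sum_{\text{grey}}(\beta+4)+r ,
\end{equation}
where $r$ counts the allowed rigid arcs from red to blue. Let $g$ be the
number of grey segments, so that $k=g+r$.

Suppose that a bundle has a blue segment. Then each of its ends that is not
blue is cut off from that segment by its own grey segment. So the bundle
contributes at most $\beta$ per grey segment to the left side
of~\eqref{cut}. Any other bundle contributes at most that amount plus
$2\sigma(\mathcal B)$. Hence the sum of $2\sigma(\mathcal B)$ over the
bundles without blue exceeds $4g+r$.

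In a sheet that meets no merged bundle, at most one bundle has
$\sigma\ne0$, and then $\sigma=\pm1$. If that bundle has no blue segment,
the sheet is entirely red or contains a grey segment. Therefore
\begin{equation}\label{cut2}
  2\,\#\{\text{entirely red sheets}\}
  +\sum_{\mathcal B\text{ special, without blue}}2\sigma(\mathcal B)>k .
\end{equation}
The same holds with red and blue exchanged and $\sigma$ negated, because the
supplies sum to zero.

Let $U$ be the smaller of the red and the blue vertex sets. Then $(U,Z)$ is
a separation. The sum in \eqref{cut2} is $O(1)$, so $U$ contains at least
$k/2-O(1)$ sheets. By (S3) with $\varepsilon=1/(4C')$ and
\eqref{Zbound}, it contains at most $k/4+O(1)$. So $k=O(1)$ and $|Z|=O(1)$.
But by \eqref{cut2}, $U$ contains a sheet, or all but $O(1)$ vertices of a
special bundle. This contradicts Lemma~\ref{smallsep}.

\medskip\noindent\emph{Step 6: the Hamiltonian path.}
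Add one unit of flow around every gluing cycle. At most $\beta+5$ units now
pass through a segment. Realize each unit on a rigid arc by its edge. Then
realize each unit on a broad arc by an edge with its positive end in the
tail segment and its negative end in the head segment. There are about $m/2$
choices, and each segment receives at most $2W$ ends. As $m$ is large, a
greedy choice keeps all ends in a bundle at heights at least $s$ apart.

Prescribe these ends as terminals. A unit leaving a bundle lowers the
running flux by one, and a unit entering raises it. So conservation of flow
and the bound $\beta+5$ give the hypotheses of Step~1. The resulting
factors and the chosen edges form a spanning subgraph $F$. All its degrees
are $2$, except at the two possible free ends.

It remains to show that the chosen edges connect the bundles. If they do
not, color one component red and the rest blue. Every gluing cycle has a
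single color. By the prisms of rank $1$, so does every cell. The argument of
Step~4, with gluing cycles in place of transit cycles, gives $|Z|=O(1)$.
Both colors contain a sheet, contrary to Lemma~\ref{smallsep}. Since all
factors are coherent, Lemma~\ref{glue} applies to $F$.
\end{proof}

\section{The thick case: many floaters}\label{sec:thick}

\begin{proposition}\label{thick}
A thick sequence of posets without twins has an $(M,W,D)$-scaffold for every
$M$, with $W$ an absolute constant and $D=O(\log M)$.
\end{proposition}

The sheets will be the boxes of Section~\ref{sec:boxes}. The \emph{gain} of
a box is its size divided by its longest side. We show that few boxes have
small gain, and that the others are heavy.

\subsection{Boxes of small gain}

\begin{lemma}\label{splits}
If $K(Q)>4g$, then the number of order ideals $I$ of $Q$ with
$K(I)+K(Q\setminus I)\le g$ is bounded in terms of $g$.
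\end{lemma}

\begin{proof}
Let $I,I'$ be two such ideals with $|I'\setminus I|>2g$. Then longest chains
of $I'$ and of $Q\setminus I$ share an element. Follow the first chain up to
this element and the second one after it. The resulting chain misses at
most $2g+|I\setminus I'|$ elements, so $|I\setminus I'|>2g$ as well.

Hence the top of a longest chain of $I$ lies in $I\setminus I'$, and that of
$I'$ lies in $I'\setminus I$. These tops are incomparable. As $Q$ has width
at most $g+2$, at most $g+2$ of our ideals can differ pairwise in more than
$4g$ elements. The width also bounds the number of ideals that differ from a
given one in at most $4g$ elements.
\end{proof}

\begin{lemma}\label{gain}
In a thick sequence, the number of boxes of gain less than $g$ is bounded in
terms of $g$. The longest side of such a box is large. If its step has
slider $x$ in the stripped part $S$, then an $x$-column over a neighboring
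word of $A(S-x)$ also has slider $x$ at this step.
\end{lemma}

\begin{proof}
Such a box has $d\le1+\log_2g$ steps, and all sides but the longest are less
than $g$. By Lemma~\ref{boxes}(c), the longest side and $K(S)$ are large,
while the parts $I,J$ of that step satisfy $K(I)+K(J)\le gd$.

By Lemma~\ref{boxes}(b), $P$ has width at most $4d+1$. So there are
boundedly many choices for each of the other steps, and for $x$ and its stop
$y$, which covers $x$. Lemma~\ref{splits}, applied to $S-x-y$, bounds the
choices for $I$.

Let $x'$ be the other member of the pair. Either $x'$ is the least element
of $I$, or by its priority it belongs to the pair of the next step. In both
cases a letter above $x'$ occurs among the first $g+1$ letters of $I$. The
first letter above $x$ comes much later, and one swap does not change this.
\end{proof}

\subsection{Boxes of large gain}

\begin{lemma}\label{window}
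\mbox{}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $j(w)\le\ell$ and $K(P)>2r(\ell+1)$, then some $2r(\ell+1)$
consecutive letters of $w$ form a poset with at least $2^r$ words.
\item A poset with $q$ elements has at most $(q^2+1)^{2\ell+1}$ words with
at most $\ell$ jumps.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The jumps cut $w$ into at most $\ell+1$ chains. Delete those with fewer
than $2r$ letters, and delete $r-1$ letters from both ends of the others.
What remains is not a chain. So for two consecutive survivors, the $r$th
last letter of the first is incomparable to the $r$th letter of the second.
Then the last $r$ letters of the first are incomparable to the first $r$
letters of the second. These $2r$ letters can be ordered in
$\binom{2r}{r}\ge2^r$ ways, and they lie within the stated length.

(b) Call a position \emph{forced} if its letter is the only available letter
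above the preceding one. Consider an unforced position that is not the first
and does not follow a jump. Some other letter has just become available
there. When that letter is placed, it follows a jump. So at most $2\ell+1$
positions are unforced, and they and their letters determine the word.
\end{proof}

\begin{lemma}[Spreading]\label{spread}
In a thick sequence, every separation satisfies
\[
  \sum_{H}\frac{|H\cap U|}{|H|}\le\bigl(Cg^{-1/2}+o(1)\bigr)|Z| ,
\]
where $H$ runs over the boxes of gain at least $g$ and $C$ is absolute.
\end{lemma}

\begin{proof}
Spread one unit of mass uniformly over each of these boxes. We move the mass
along edges of $A$. The \emph{load} of a vertex is the mass that passes
along its edges. If all loads are at most $\lambda$, the mass in $U$ changes
by at most $\lambda|Z|$. We shall reach density $O(1/(K^2n))$ with load
$O(g^{-1/2})+o(1)$. This suffices, because Theorem~\ref{iso} gives
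$|U|\le2Kn|Z|$.

\medskip\noindent\emph{First stage: density $O(2^{-j(w)/10}/n)$.}
Consider a box with $d$ steps, longest side $h$ and gain $\gamma$. Each of
its words $w$ has mass $1/(h\gamma)$. Since $\gamma\ge\max(g,2^{d-1})$,
Lemma~\ref{boxes}(b) gives
\begin{equation}\label{gamma}
  1/\gamma=O\bigl(g^{-1/2}\,2^{-j(w)/8}\bigr).
\end{equation}
If $d(h+1)\ge n/2$, the mass of $w$ is at most $3d/(\gamma n)$, and we leave
it in place.

Otherwise call a letter \emph{touched} if it belongs to $I\cup\{x,y\}$ for
some step. At least $n/2$ letters are untouched, and each of them is below
all later letters. They form at most $d+1$ runs. Let $c$ be the last letter
of a longest run. As $c$ is not idle, some earlier letter is incomparable to
$c$. Let $z$ be the last one. It precedes the run. All letters between $z$
and $c$ are below $c$, so none is above $z$. Thus the $z$-column of $w$ has
at least $n/(2d+2)$ vertices.

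If $z$ is a stop, first slide its slider up to $z$, carrying the mass of $w$
along. This stays in the box and causes load $O(d^2/\gamma)$. Then, in all
cases, spread the mass uniformly over the $z$-column.

Fix a $z$-column, over a word $b$ of $P-z$ with $j$ jumps. Every box that
sends mass to it has $d=O(j+1)$, and sends the mass of at most $h+d$ words.
We claim that there are $O((j+1)^2)$ such boxes.

If $z$ is a stop, the box contains the lowest word of the column, which
determines it. Suppose that $z$ is not a stop. Then the box contains a word
of the column in which only sliders separate $z$ from a following stop $y$,
with $y<c$. For a non-slider $z$ this follows from Lemma~\ref{boxes}(a). If
$z$ is a slider, it has no stop, since that stop would be above $z$ and
precede the untouched run. So $z$ can slide to the end of its part, and that
part is followed by a stop.

Let $(x,I,y)$ be the step of this stop. We cannot have $I=\{z\}$, for then
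$z$ would be the other member of the pair, giving $z<y<c$. So $x$ takes part
in a jump of $b$, and $y$ is the first letter of $b$ above $x$. This leaves
at most $2j$ choices for $y$, and $O(j+1)$ for the position of $z$. The
claim follows.

A word $w$ lies on at most $2j(w)$ non-trivial columns, and the number of
jumps varies by $O(1)$ along a column. By \eqref{gamma}, the load at $w$ is
therefore at most $g^{-1/2}2^{-j(w)/8}$ times a polynomial in $j(w)$. The new
density has a bound of the same form, divided by $n$.

\medskip\noindent\emph{Second stage: density $O(1/(K^2n))$.}
Put $\ell=\lceil\log^2K\rceil$, $r=\lceil K^{1/10}\rceil$ and
$q=2r(\ell+1)$. Words with more than $\ell$ jumps already have the required
density. For any other word, choose a window of $q$ positions by
Lemma~\ref{window}(a). Spread its mass uniformly over the words that agree
with it outside the window.

For one window, Theorem~\ref{iso} and max-flow min-cut allow this with load
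$O(q^2/n)$. By Lemma~\ref{window}(b), the resulting density is
$O((q^2+1)^{2\ell+1}2^{-r}/n)$. A word that is involved has at most
$\ell+q+1$ jumps, and the window contains one of them. So it is involved for
$O(q^2)$ windows. As $n\ge K$, the total load $O(q^4/n)$ is $o(1)$, and the
total density is $O(1/(K^2n))$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
Call a step \emph{short} if its side is less than $M$. Run the recursion
until a step is not short, or until the product of the sides reaches $M$.
One of these happens within $1+\log_2M$ steps, by Lemma~\ref{boxes}(c). The
words with the same steps up to this point form a cell.

If the last step is not short, its path is the line, and all other factors
form the base. Otherwise the line is a Hamiltonian path in the product of
the paths of the steps, and the remaining parts form the base. Each box is
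the product of the line with a box of the base. A Hamiltonian path in the
latter makes it a sheet.

\medskip\noindent\emph{(S1).}
If all steps of a cell are short, its sheets have large width by
Lemma~\ref{boxes}(c). So a narrow sheet has gain less than $30$, and its line
is its longest side. By Lemmas~\ref{gain} and~\ref{boxes}(b), the number of
narrow columns and the number of their jumps have absolute bounds.

With $x$ and $S$ as in Lemma~\ref{gain}, merge each narrow sheet with all
narrow sheets and regular bundles that contain a column over a neighboring
word of $A(S-x)$. This graph is large and connected, so every merged bundle
contains a regular one. A sheet of width one arises only from a singular
word at the first step. Its partner is a single box, whose first columns lie
in the same merged bundle. So the caps of Section~\ref{sec:bundles} apply,
and a regular bundle supplies at least $10$ unused couples.

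\medskip\noindent\emph{(S2).}
An adjacent swap that is not of rank $1$ moves a slider or a stop of one of
the steps that define the cell. So $D\le4(1+\log_2M)$.

Give the swap rank $2$ if both words have the same short steps, followed by
different steps that are not short. Let $x$ be the common slider of these
last steps, or the first member of the pair if the sliders differ. The swap
moves the stop of $x$ in one of the words. Sliding $x$ through the positions
before the swapped letters gives a family with at least $M-1$ rungs. Its
rails have rank $1$.

Give all other swaps rank $3$. The \emph{head} of a word is the shortest
prefix that contains all letters touched by the short steps of its cell. If
the last step is not short, we also include the first $M$ letters of its
stripped part. Apart from $O(1)$ letters, the head consists of letters that
are below all later ones. So the rest of the word has large $K$, and hence a
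large number of words.

A swap of rank $3$ lies within one letter of the head of one of its ends.
Take the shortest prefix length that covers both heads and the swap. Reorder
the common suffix along a spanning tree of maximum degree at most $4$. This
changes neither the short steps nor the heads. It therefore gives a family,
whose rails have rank $1$ or $2$.

\medskip\noindent\emph{(S3).}
Declare the boxes of gain at least $g$ heavy, with $g$ large in terms of
$\varepsilon$, and apply Lemma~\ref{spread}. Take a column along the longest
side of any other box. Walk in $A(S-x)$ to the nearest word whose column
does not lie in a box of gain less than $g$. By Lemma~\ref{gain} this takes
$O(1)$ steps, and $x$ remains the slider. Consecutive columns are parallel,
and the last one is a transversal of a heavy box. The same applies to the
columns of a sheet that meets a merged bundle.
\end{proof}

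\section{The thin case: at least three long floaters}\label{sec:thin}

\begin{proposition}\label{thin}
A thin sequence with at least three long floaters has an $(M,W,2K)$-scaffold
for every $M$, with $W$ independent of $M$.
\end{proposition}

\begin{proof}
Take a stretch of length $\Omega(n)$, and let $c^-<c<c^+$ divide it into
quarters. Group the words into \emph{blocks} according to the set
$Y\subseteq X$ that precedes $c$. A block is a product $G(P^-)\bx G(P^+)$,
formed by the letters before and after $c$. If $Y\ne\emptyset$ then
$n(P^-)=\Omega(n)$, and if $Y\ne X$ then $n(P^+)=\Omega(n)$. So both factors
are large, with two possible exceptions. One is $Y=X$ when no long floater
lies above the stretch. The other is its mirror image.

In the first exception, take a maximal element $v$ of $X$. Redistribute the
blocks $Y=X$ and $Y=X-v$ according to whether $v$ precedes $c^+$. The words
with $v$ after $c^+$ again form a product. Its right factor has $\Omega(n)$
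non-idle elements, and its left factor is large because of the other long
floaters. The words with $v$ before $c^+$ form a \emph{zone}. They are the
words of a poset $Q$, obtained from $P$ by adding relations, and $Q$ still
has three long floaters. All $v$-columns of $Q$ have length $\Omega(n)$ and
end just before $c^+$. We count heights from this end.

Treat the second exception dually. If both occur, then $X$ contains all long
floaters. So $|X|\ge3$, and the four blocks involved are distinct.

In a product, split both factors by Lemma~\ref{long}. The paths of the left
factor are the lines, the right factor is the base, and the products of two
paths are the sheets. The size of such a sheet divided by $n$ is large.

In the zone, the lines are the $v$-columns and the bases are the bottom
classes. Split each non-singular class by Lemma~\ref{long}, but keep a class
that is a path in one piece. For fixed $g$, only $O(1)$ classes have at most
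$g$ non-idle elements. Indeed, let $y$ be the last letter below $v$, and take
a long floater other than $v$ and $y$. In such a class, $y$ cuts the spine
within $g+1$ places of an end of that floater's range. Hence only $O(1)$
sheets have width below any given constant.

\medskip\noindent\emph{(S1).}
Merge each narrow sheet with the narrow sheets and regular bundles adjacent
to it in the base of its zone. The caps come from Lemma~\ref{partner},
applied to the dual of $Q$.

A free end is a concatenation of two chains of $Q$, the first ending in $v$.
The second chain then contains the stretch, and so the first contains $X$.
Every added relation leads from $X$ to an element at or above $c$. So both
are chains of $P$, and the free end has degree one in $G(P)$.

\medskip\noindent\emph{(S2).}
In a product, a swap in the left factor that is not on a line has rank $2$.
Its family is obtained by varying the right factor. In a zone, a swap that
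changes the class has rank $2$. Its family is obtained by sliding $v$ on its
side of the swapped letters.

The remaining swaps exchange a floater with $c^-$, $c$ or $c^+$, and get rank
$3$. Cut the word at these four letters, and reorder the intervals between
the cuts. Another long floater makes this family large. Its rails stay inside
the products and zones.

\medskip\noindent\emph{(S3).}
Declare the sheets with at least $2Kn/\varepsilon$ vertices heavy.
Theorem~\ref{iso} gives $|U|\le2Kn|Z|$, which implies the required
inequality. The other sheets lie in the zones and have $O(1)$ columns in
all. The base of a zone is large and connected, so all its columns are
tethered.
\end{proof}

\section{The low-dimensional cases}\label{sec:low}

\subsection{At most two floaters}

\begin{proposition}\label{two}
If $P$ is sign-balanced and $K(P)\le2$, then $G(P)$ has a Hamiltonian path.
\end{proposition}

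\begin{proof}
For $K\le1$ the graph is a path. Otherwise let $u,v$ be the floaters. We show
that $V$ is a rectangular grid, plus at most one partial row that starts at a
corner. Such a graph can be traversed row by row.

Suppose that $u\parallel v$, and that the range of $v$ ends no earlier than
that of $u$. The $v$-columns stand over a path and have the same top height.
Their bottom height changes at most once along the path, and then by one.

If $u<v$, record the gaps of the spine in which $u$ and $v$ lie. This gives a
rectangle with $t\ge0$ diagonals removed at one corner. Give that corner the
sign $+$. The rectangle has signed size $0$ or $1$, and the removed part has
signed size $1-2+3-\dots\pm t$. So balance forces $t\le1$.
\end{proof}

\subsection{At most two long floaters}

\begin{lemma}[Closing a bundle]\label{closing}
Let $\mathcal B$ be a bundle with $\sigma(\mathcal B)=0$, a large core, and a
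base of bounded degree. Suppose that it has two caps, with at most one free
end in all, and that $|\ft|<\nu$. Suppose also that all but $O(1)$ snakes of
each cap lie in disjoint connected sets of $O(1)$ columns, each set having
flux zero and meeting no other snake. Then $\mathcal B$ has a coherent
factor. It has two terminals if there is a free end, and none otherwise.
\end{lemma}

\begin{proof}
Cancel within all the given sets simultaneously, and then among the
remaining snakes. Do this from both ends of the core. By \eqref{flux}, the
two fluxes are equal, or differ by one if there is a free end. In the latter
case, terminate one snake on the side with the larger absolute flux. Now
apply Lemmas~\ref{states} and~\ref{coherent}.
\end{proof}

\begin{proposition}\label{low}
Take a thin sequence of sign-balanced posets without twins, with $K\ge3$ and
at most two long floaters. Suppose that $G$ has at most one vertex of degree
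one. Then $G$ has a Hamiltonian path, and a Hamiltonian cycle if it has no
such vertex.
\end{proposition}

\begin{proof}
In each case we construct a subgraph to which Lemma~\ref{glue} applies.

\medskip\noindent\emph{Case 1: there is one long floater $v$.}
The $v$-columns form one bundle with a large core. Cutting at a large stretch
writes its base as $B=G(P^-)\bx G(P^+)$, which has size $O(1)$. By duality,
assume that $P^-$ is not a chain. The top height depends only on the second
coordinate. So we may cap the top by splitting every copy of $G(P^-)$ into
couples and triples. Cap the bottom by Lemmas~\ref{boxes}(d)
and~\ref{partner}. Lemma~\ref{closing} applies unless $|\ft|=\nu$.

If $P^+$ is not a chain, $B$ is tiled by grids with sides $2$ and $3$. Then
$\nu>|B|/3\ge|\ft|$. So suppose that $P^+$ is a chain and $|\ft|=\nu$. The
top cap then consists of triples whose middle vertices all have the same
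sign. These $\nu$ middles form one side of the bipartite graph $B$. With a
free end we have $|\fb|=\nu-1$, and the proof of Lemma~\ref{closing} still
works.

Without a free end, the bottom cap also has $\nu$ snakes, one at each middle.
Suppose that $i\ge1$ middles are matched outside their own triples. Their
triples have $2i$ ends, of which at most $i$ are occupied. So one of these
snakes can pivot into its own triple. Once all have done so, each can pivot
between the two ends of its triple. This links the two caps and makes every
end straight at some time. Lemma~\ref{coherent} applies.

\medskip\noindent\emph{Case 2: there are two long floaters $u,v$, which are
incomparable or whose ranges share $O(1)$ elements.}
The $v$-columns again form one bundle with a large core, and $\nu$ is large.
Let $y$ be the first letter above $v$ in a base word. It comes no later than
the first spine element above $v$. Any element of the range of $v$ that
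follows $y$ is incomparable to $y$, and there are $O(1)$ of these. So there
are $O(1)$ top classes, and dually $O(1)$ bottom classes.

Since $e(P-u-v)=O(1)$, a class with $n'$ non-idle elements has $O(n'+1)$
words. Lemma~\ref{long} splits it into $O(1)$ paths. Both caps thus have
$O(1)$ snakes, and Lemma~\ref{closing} applies.

\medskip\noindent\emph{Case 3: there are two long floaters $u<v$, whose
ranges share a large number of elements.}
Put $R=P-u-v$, so that $e(R)=O(1)$. As in Case~2, the top classes of the
$v$-columns split into $O(1)$ paths. All but $O(1)$ bottom classes are
\emph{slabs}: copies of $G(R)$ in which $u$ is the last letter below $v$ and
lies between two idle elements of $R$. The other bottom classes split into
$O(1)$ paths. The number $\ell$ of slabs is large.

The signed size of a column is half the sum of the signs of its ends. The
bottoms over a slab are the words of $R$ with $uv$ inserted, and their signs
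do not depend on the place of insertion. Hence
\[
  0=2\sigma(V(P))=\pm\ell\,\sigma(V(R))+O(1),
\]
and $R$ is sign-balanced. Take a large stretch with $X=\{u,v\}$ and inner
gaps $0,\dots,L$. It writes $G(R)=G(R^-)\bx G(R^+)$. By duality we may assume
that $R^-$ is sign-balanced. Fix a splitting of $G(R^-)$ into couples and
triples, and use it in every copy.

We extend the partition (T1)--(T3) of the triangle to a partition of $V$ into
bundles.
\begin{itemize}
\item Each zigzag (T3), multiplied by $G(R)$, is a bundle.
\item $\mathcal B_1$ consists of the other words with $u$ in or before gap
$4N$. Its columns are traced by $v$.
\item $\mathcal B_2$ consists of the words with $u$ after gap $4N$ and $v$
after gap $6N$. Its columns are traced by $u$.
\end{itemize}
All have large cores. In the zigzag bundles and in $\mathcal B_2$, both end
heights are constant on each copy of $G(R^-)$. So these bundles have
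$\sigma=0$, and their caps have flux zero on each copy. It follows that
$\sigma(\mathcal B_1)=0$.

The top height in $\mathcal B_1$ depends only on the word of $R^+$, so its
top cap can be made from $O(1)$ paths. Its bottom cap has flux zero on each
slab and $O(1)$ further snakes. Here the $O(1)$ slabs that serve as partners
are counted with the other classes. So Lemma~\ref{closing} applies to every
bundle. We place all moves and rests in the middle of the cores.

Finally, choose a word $r$ of $R$ whose column is straight in the fixed
caps. At $r$, the first edge of each zigzag moves $v$ while $u$ is in gap
$N+1$. It forms a switch with the straight column of $\mathcal B_1$ that has
$u$ in gap $N$. The last edge of the zigzag $i=0$ moves $u$ while $v$ is in
gap $6N$. It forms a switch with the straight column of $\mathcal B_2$ that
has $v$ in gap $6N+1$. These switches are disjoint and connect all the
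bundles.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{theorem}[Ruskey's conjecture for large posets]\label{main}
There is a constant $N_0$ such that $G(P)$ has a Hamiltonian path for every
sign-balanced poset $P$ with $e(P)\ge N_0$. If moreover $K(P)\ge3$ and $G(P)$
has no vertex of degree one, then $G(P)$ has a Hamiltonian cycle.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $e(P)\to\infty$. Delete
their idle elements. Since $e(P)\le n!$, we have $n\to\infty$.

By Proposition~\ref{two}, $K\ge3$. By Theorem~\ref{prism}, there are no
twins. By Lemma~\ref{pendant} and Theorem~\ref{twochains}, $G$ has at most
one vertex of degree one. Pass to a subsequence of one of three kinds.
\begin{enumerate}[label=(\arabic*)]
\item It is thick. Apply Proposition~\ref{thick} and Theorem~\ref{routing}.
\item It is thin with at least three long floaters. Apply
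Proposition~\ref{thin} and Theorem~\ref{routing}.
\item It is thin with at most two long floaters. Apply
Proposition~\ref{low}.
\end{enumerate}
In each case the late members of the subsequence are not counterexamples.
\end{proof}

\begin{remark}[The use of balance]
In cases (1) and (2), sign-balance enters only once: it makes the supplies in
Step~5 of Theorem~\ref{routing} sum to zero. The proof never needs to know
why a poset is balanced.
\end{remark}

\section{Conclusion}

Ruskey's conjecture holds with at most finitely many exceptions, up to idle
elements. The parity defects of a large poset are sparse enough to be carried
to one another along long parallel paths, and the same paths provide the
switches that join everything into one listing.

\subsection{Future work}

\begin{itemize}
\item \emph{The remaining cases.} The constants in
Section~\ref{sec:routing} are far too large for a computer search to finish
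the conjecture. Small posets seem to need a more economical way to transport
parity.
\item \emph{Adjacent swaps.} In $A(P)$, two neighboring columns can lack a
horizontal edge, at the height where the slider separates the swapped
letters. It is natural to ask whether the main theorem holds for $A(P)$.
\item \emph{Unbalanced posets.} Does $G(P)$ always have a path through all
words of the less frequent sign? For adjacent swaps, and with the missed
words attached as spurs, this would extend Verhoeff's theorem to all posets.
\end{itemize}

\end{document}
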